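\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\numberwithin{equation}{subsection}
\renewcommand{\theequation}{\thesubsection.\alph{equation}}
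\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\title[Selmer ranks in Kummer twist families]
{Selmer Ranks in Kummer Twist Families of $2$-Power Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m\geq 4$ be a power of $2$, and let $A/\Q$ be an abelian variety of dimension $m/4$ with a Galois-equivariant action of $\Z[\mu_m]$. Let $A_D$ be its twist by the Kummer class of an integer $D$. We prove that
$$
\corank_{\Z_2}\Sel_{2^\infty}(A_D/\Q)\leq 1
$$
for $100\%$ of $D$. In particular, for every genus $g$ that is a power of $2$, almost all of the Jacobians of the curves $y^2=x^{2g+1}+Dx$ have rank at most one.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Birch and Swinnerton-Dyer conjecture in families}
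For an elliptic curve $E/\Q$ of analytic rank at most one, the Birch and Swinnerton-Dyer conjecture is by now well understood. Gross, Zagier and Kolyvagin proved the rank part. Jetchev, Skinner and Wan \cite{JSW} proved the $p$-part of the leading term formula in rank one, for semistable $E$ and good primes $p\geq5$ with $E[p]$ irreducible. A recent preprint \cite{OA} announces the whole conjecture for every $E/\Q$ whose $p^\infty$-Selmer group has corank at most one for some prime $p$.

The reach of such theorems depends on how often the corank is at most one. Following Goldfeld \cite{Gol}, one expects this for $100\%$ of the members of any natural family of abelian varieties with no extra endomorphisms over the base field, whatever their dimension. For the quadratic twists of an elliptic curve over $\Q$ it is a theorem of Smith \cite[Thm.~1.1]{Sm25}. Here we prove it for twists of arbitrarily large $2$-power degree by automorphisms that are not defined over $\Q$.

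\subsection{Main result}
Let $m\geq 4$ be a power of $2$. Let $A/\Q$ be an abelian variety of dimension $m/4$ with a $G_\Q$-equivariant embedding $\Z[\mu_m]\hookrightarrow\End(A_{\ov\Q})$. A non-zero integer $D$ has a class in $\Q^\times/\Q^{\times m}=\HH^1(\Q,\mu_m)$ and so defines a twist $A_D/\Q$. Integers are always ordered by absolute value.

\begin{thm}\label{thm:main}
For $100\%$ of the integers $D$ one has
$$
\rk A_D(\Q)\ \leq\ \corank_{\Z_2}\Sel_{2^\infty}(A_D/\Q)\ \leq\ 1 .
$$
\end{thm}

\noindent There is no hypothesis on the reduction of $A$ or on its CM type.

\begin{coro}\label{cor:hyp}
Let $g$ be a power of $2$. For $100\%$ of the integers $D$, the Jacobian of the genus $g$ curve $y^2=x^{2g+1}+Dx$ has $2^\infty$-Selmer corank, and hence rank, at most one over $\Q$.
\end{coro}

The same proof bounds ranks of elliptic curves over pure fields.

\begin{coro}\label{cor:pure}
Let $E/\Q$ be an elliptic curve with $j(E)=1728$ and let $N\geq1$. For $100\%$ of the integers $D$,
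$$
\rk E\big(\Q(D^{1/2^N})\big)\leq \rk E(\Q)+2N-1 .
$$
\end{coro}

The closest earlier work is that of Smith \cite{Sm17,Sm22,Sm25}. It treats twists by roots of unity that commute with the Galois action, under conditions on the residual representation, and it does not apply to these families. Koymans and Smith \cite{KS} studied $3$-Selmer groups of cubic twists. Kane and Thorne \cite{KT} studied the isogeny Selmer groups of the curves $y^2=x^3-Dx$. Shnidman and Weiss \cite{SW} bounded average ranks in certain Kummer families of degree $2\cdot3^N$.

The main difficulty of this paper arises only when $m\geq8$. For $m=4$ the $A_D$ are elliptic curves, and \cite{OA} turns Theorem \ref{thm:main} into the full Birch and Swinnerton-Dyer conjecture for almost all of them. For $m\geq8$ we fall short of that conjecture. We prove the predicted bound on the Selmer corank, but nothing about the $L$-functions of the $A_D$ or the odd parts of their Tate--Shafarevich groups.

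\subsection{Outline of the proof}
We write the relevant pro-$2$ Galois group as a quotient of a free group on inertia generators. Selmer cocycles are then solutions of a linear system with one equation for each prime factor of $D$. The Magnus expansions of the Frobenius elements show that, modulo any fixed power of $2$, each coefficient of this system is a sum of functions of boundedly many of those primes. This description goes back to Koch \cite{Koch} and Morishita \cite{Mor}.

Two independent approximate solutions $f,f'$ determine a $2$-adic integer $\beta$, a form of the Cassels--Tate pairing. It is highly divisible when $f'$ comes from a true solution. We show that, as $D$ varies, $\beta$ is rarely so divisible. The source of randomness is Smith's: one varies several small prime factors of $D$ and one large one, and applies the Chebotarev theorem to the large prime in a governing field built from the small ones. Our governing fields, and the pattern by which the varying primes are chosen, are taken from \cite{Sm17,Sm22}. The terms that involve fewer primes are removed by the box norm inequality of Babai--Nisan--Szegedy and Gowers \cite{BNS,Gow}.

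This works directly only if the leading terms of $f$ and $f'$ are independent. When $m\geq 8$ they need not be, because $f'$ can be close to $\lambda f$ for a real element $\lambda$ of $\Q_2(\mu_m)$. Such a $\lambda$ almost commutes with the Galois action, but $\lambda f$ is not a solution and cannot simply be subtracted. Smith describes a related obstruction from residual endomorphisms in \cite[\S1.2]{Sm25}. To get past it we derive from global reciprocity an identity attached to the form $\langle\lambda\,\cdot\,,\cdot\rangle$, which is not Galois invariant. The identity allows $f'$ to be replaced by $f'-\lambda f$ in $\beta$, at the cost of terms that are harmless for the box norm (Proposition \ref{prop:skew}). The quadratic refinement used in its proof is in the spirit of Poonen and Rains \cite{PR}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} restates the theorem for Galois representations and collects the facts that we quote. Section \ref{sec:linear} sets up the linear system and normalizes pairs of solutions. Section \ref{sec:rec} defines $\beta$ and proves the identity. Section \ref{sec:boxes} contains the analytic estimates, and Section \ref{sec:proof} completes the proofs.

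\section{Preliminaries}\label{sec:prelim}

Let $K=\Q_2\otimes\Q(\mu_m)$, a field of degree $e=m/2$ over $\Q_2$ on which $G_\Q$ acts. Let $\cO$ be its ring of integers, $\zeta$ a generator of $\mu_m$, and $\pi=1-\zeta$. We normalize $\ord\pi=1$, so that $\ord 2=e$. A bar denotes complex conjugation, $K^+$ is its fixed field, $\cO^+=\cO\cap K^+$, and $\tr=\tr_{K/\Q_2}$. Let $\kappa$ be the $2$-adic cyclotomic character. We write $[a/p]\in\F_2$ for the additive Legendre symbol.

\subsection{Galois representations}\label{subsec:reps}
Let $V$ be a continuous $\Q_2$-representation of $G_\Q$. We assume that
\begin{equation}\label{geom}
\text{$V$ is unramified almost everywhere and de Rham at $2$,}\tag{geom}
\end{equation}
\begin{equation}\label{line}
\text{$V$ is a one-dimensional $K$-vector space, and $g(au)=g(a)g(u)$ for $a\in K$.}\tag{line}
\end{equation}
We also assume that there is a non-degenerate, alternating, equivariant pairing
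\begin{equation}\label{sympl}
\langle\,,\rangle\colon V\times V\to\Q_2(1)\quad\text{with}\quad\langle au,w\rangle=\langle u,\bar aw\rangle .\tag{sympl}
\end{equation}
Then $\langle u,w\rangle=\tr h(u,w)$ for a unique $h\colon V\times V\to K(1)$ that is $K$-linear in $u$. It is equivariant, and $\ov{h(u,w)}=-h(w,u)$.

Fix an $\cO$-lattice $T\subset V$ with $h(T,T)\subset\cO$, and put $V^j=\pi^jT$. The group $G_\Q$ acts through the pro-$2$ group $\cO^\times\rtimes\Gal(K/\Q_2)$. Each $V^j/V^{j+1}$ has order $2$, so
\begin{equation}\label{eq:unip}
(g-1)V^j\subset V^{j+1}\qquad(g\in G_\Q).
\end{equation}
The same holds for the $\pi$-adic filtration of $K(1)$.

Choose $m$-th roots of $-1$ and of the primes, and define $D^{1/m}$ as the corresponding product. Put $\chi_D(g)=g(D^{1/m})/D^{1/m}$. Let $V_D$ be the space $V$ with $g$ acting as $\chi_D(g)g$. It satisfies the same three hypotheses, with the same pairing. Let $\HH^1_f(\Q,V_D)$ be its Bloch--Kato Selmer group. The local conditions $\HH^1_f(\Q_v,V_D)$ are isotropic for the cup product \cite[Prop.~3.8]{BK}. We will prove:

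\begin{thm}\label{thm:rep}
Under \eqref{geom}, \eqref{line} and \eqref{sympl}, $\dim_{\Q_2}\HH^1_f(\Q,V_D)\leq1$ for $100\%$ of $D$.
\end{thm}

Let $\Sigma$ be a finite set of places containing $\infty$, $2$ and the primes at which $V$ ramifies. It suffices to show, for every such pair $(V,\Sigma)$, that there are $o(X)$ exceptions among the positive squarefree $D\leq X$ prime to $\Sigma$. Indeed, let $D_0$ be the product of the sign of $D$, its $\Sigma$-part and the squarefull part of the rest. Outside a set of arbitrarily small density, $D_0$ takes finitely many values. For each value we replace $V$ by $V_{D_0}$ and enlarge $\Sigma$. From now on
$$
D=p_1\cdots p_n,\qquad p_1<\dots<p_n,\quad p_i\notin\Sigma,\quad n\geq1 .
$$
Put $a_\infty=-1$ and $a_p=p$. Let $\cQ\subset\Q^\times/\Q^{\times2}$ be generated by the $a_v$ with $v\in\Sigma$.

\subsection{Presentations of Galois groups}\label{subsec:pres}
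Let $\cP$ be a finite set of primes outside $\Sigma$ and let $S=\Sigma\cup\cP$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $S$. For $v\in S$ let $G_v$ be the maximal pro-$2$ quotient of $G_{\Q_v}$. A choice of place above $v$ gives a map $G_v\to G$.

The group $G_v$ has a minimal presentation $F_v/R_v$, where $F_v$ is free pro-$2$ on elements $g_{v,i}$ and $R_v$ is normally generated by one element $r_v$. Moreover $\HH^2(G_v,\mu_{2^N})=\HH^2(\Q_v,\mu_{2^N})$ for all $N$; see \cite[Ch.~VII, \S5]{NSW}. For an odd prime $p$ we take as basis a generator $\tau_p$ of inertia and an arithmetic Frobenius $\sigma_p$, with $r_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}$. For $p\in\cP$ we require that $\chi_p(\tau_p)=\zeta$.

Let $F$ be the free pro-$2$ group on letters $x_v$, $v\in S$. Map $x_\infty$ to complex conjugation, $x_2$ to an inertia element at $2$ on which $\kappa$ takes the value $5$, and $x_p$ to $\tau_p$ for odd $p$. Modulo the Frattini subgroup, these images form the basis dual to the classes $a_v$. So $F\to G$ is a minimal presentation. Let $R$ be its kernel.

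Lift each $G_v\to G$ to a map $F_v\to F$ that sends complex conjugation to $x_\infty$, and $\tau_p$ to $x_p$. We use the same names for elements of $F_v$ and their images. Write $\partial_{v,i}\in\Z_2[\![F_v]\!]$ for the Fox derivative $\partial r_v/\partial g_{v,i}$.

\begin{lem}\label{lem:rec}\hfill
\begin{itemize}
\item[\rm(a)] $\kappa(\partial_{v,i})=0$ for all $v$ and $i$.
\item[\rm(b)] There are $\eps_v\in\Z_2^\times$ and $\omega_v\in R$ such that, in the $G$-module $R^{\rm ab}$,
$$
\sum_{v\in S}\eps_vr_v+\sum_{v\in S}\big(x_v-\kappa(x_v)\big)\omega_v=0 .
$$
\item[\rm(c)] $R$ is normally generated by the $r_v$ with $v\neq2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $v$ be finite. Evaluation at $r_v$ embeds $\Hom_{G_v}(R_v,\mu_{2^\infty})$ in $\Q_2/\Z_2$, and transgression maps it onto $\HH^2(G_v,\mu_{2^\infty})=\Q_2/\Z_2$. So the embedding is onto, and transgression is multiplication by some $\eps_v\in\Z_2$. This is a unit because the presentation is minimal. Transgression is therefore injective, so every crossed homomorphism $F_v\to\mu_{2^\infty}$ vanishes at $r_v$. This is (a). For $v=\infty$ we have $r_v=x_\infty^2$, so (a) is clear, and the local invariant is evaluation at $r_v$. We put $\eps_\infty=1$.

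The local invariants of a global Brauer class sum to zero. Hence every element of $\Hom_G(R,\mu_{2^\infty})$ kills $\sum\eps_vr_v$. This group is the Pontrjagin dual of $R^{\rm ab}/\sum_v(x_v-\kappa(x_v))R^{\rm ab}$, which gives (b).

A character of $R/R^2[R,F]$ that kills every $r_v$ gives a class in $\HH^2(G,\F_2)$ that is trivial at all places. The corresponding central embedding problem is solvable over $\Q$. After twisting by a quadratic character the solution is unramified outside $S$, so the class is zero. Thus the $r_v$ normally generate $R$. By (b), $r_2$ is redundant.
\end{proof}

\subsection{Magnus expansions}
The algebra $\Z_2[\![F]\!]$ is the ring of non-commutative power series in the $x_v-1$. For $g\in F$ write
$$
g=1+\sum_{l\geq1}\ \sum_{y_1,\dots,y_l}\mu_g(y_1\cdots y_l)\,(y_1-1)\cdots(y_l-1),
$$
where the $y_i$ run over the letters $x_v$. A crossed homomorphism $f$ on $F$ can be prescribed freely on the letters, and then
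\begin{equation}\label{eq:magnus}
f(g)=\sum\mu_g(y_1\cdots y_l)\,(y_1-1)\cdots(y_{l-1}-1)f(y_l).
\end{equation}
For an odd prime $p\neq v$ we have $\mu_{\sigma_p}(x_v)\equiv[a_v/p]\pmod2$.

\subsection{Analytic inputs}
Besides the Siegel--Walfisz theorem and the Tur\'an--Kubilius inequality, we use four facts.

First, for coefficients of modulus at most one and odd squarefree variables, \cite[Lem.~4]{HB} gives
\begin{equation}\label{eq:bilinear}
\sum_{M<a\leq2M}\ \sum_{N<b\leq2N}\alpha_a\beta_b\Big(\frac ab\Big)\ll MN\min(M,N)^{-1/32}.
\end{equation}

Second, let $\rk_4(\Delta)$ be the $4$-rank of the narrow class group of fundamental discriminant $\Delta$. By genus theory, exactly $2^{1+\rk_4(\Delta)}$ positive squarefree divisors of $\Delta$ are norms from $\Q(\sqrt\Delta)$. By \cite{FK},
\begin{equation}\label{eq:FK}
\sum_{|\Delta|\leq X}2^{\rk_4(\Delta)}\ll X .
\end{equation}

Third, let $\Phi$ be a real function on a product of $r+1$ finite sets. Let $\Phi_0,\dots,\Phi_r$ have modulus at most one, with $\Phi_i$ independent of the $i$-th variable. Repeated use of the Cauchy--Schwarz inequality gives
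\begin{equation}\label{eq:box}
\big|\E\,\Phi\,\Phi_0\cdots\Phi_r\big|^{2^{r+1}}\leq\E\prod_{\text{vertices}}\Phi .
\end{equation}
On the right one chooses two elements of each set independently and multiplies over the $2^{r+1}$ vertices of the resulting cube.

The fourth fact is a form of the Chebotarev theorem with no exceptional term.

\begin{lem}\label{lem:cheb}
Fix a finite $2$-group $U$ and an irreducible character $\chi$ of $U$ of degree greater than one. Let $M/\Q$ have Galois group $U$ and discriminant $d_M$. There is a constant $c=c(U)>0$ such that
$$
\sum_{q\leq x,\ q\nmid d_M}\chi(\Frob_q)\ll_U x\,(\log x|d_M|)^4\exp\Big(\frac{-c\log x}{\sqrt{\log x}+\log|d_M|}\Big).
$$
\end{lem}

\begin{proof}
The group $U$ is monomial, so the $L$-functions of its non-trivial irreducible characters are entire Hecke $L$-functions. A zero of $L(s,\chi)$ is therefore a zero of $\zeta_M(s)$ of order at least $\chi(1)\geq2$. In its classical zero-free region $\zeta_M(s)$ has at most one zero, and that zero is simple \cite[Thm.~5.33]{IK}. So $L(s,\chi)$ has no zero there, and the estimate is the prime number theorem of \cite[Thm.~5.13]{IK}.
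\end{proof}

\section{Selmer Groups as Kernels}\label{sec:linear}

In this section and the next, $D$ is fixed, $\cP$ contains the $p_i$, and $F$ acts on $V$ through $V_D$.

\subsection{The linear system}\label{subsec:system}
Let $\cC=T^\Sigma\oplus T^n$. We regard $f\in\cC$ as the crossed homomorphism on $F$ with the given values at the $x_v$ $(v\in\Sigma)$ and the $x_{p_i}$, and with value $0$ at the other letters. Let $f_v$ be its pullback to $F_v$. For $\lambda\in\cO$ we write $\lambda f$ for the element of $\cC$ obtained by multiplying the coordinates by $\lambda$. In general $(\lambda f)(g)\neq\lambda\cdot f(g)$.

Define $A_i\colon\cC\to T$ by
$$
A_if=f(\sigma_{p_i})-(\sigma_{p_i}-1)u_i,\qquad u_i=(\zeta-1)^{-1}f(x_{p_i}).
$$
By \eqref{eq:magnus},
\begin{equation}\label{eq:row}
A_if=\sum\mu_{\sigma_{p_i}}(y_1\cdots y_l)\,(y_1-1)\cdots(y_{l-1}-1)\big(f(y_l)-(y_l-1)u_i\big).
\end{equation}
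Only the letters belonging to $\Sigma$ or to a factor of $D$ contribute to \eqref{eq:magnus} and \eqref{eq:row}. If the coordinates of $f$ lie in $V^j$, then by \eqref{eq:unip} a word of length $l$ contributes an element of $V^{j+l-1}$.

For $v\in\Sigma$ let $Z_v\subset Z^1(F_v,T)$ be the saturated sublattice of cocycles of $G_v$ whose class lies in $\HH^1_f(\Q_v,V_D)$. Put
$$
\bA\colon\cC\longrightarrow\bigoplus_{v\in\Sigma}Z^1(F_v,T)/Z_v\ \oplus\ T^n,\qquad f\mapsto\big((f_v)_v,(A_if)_i\big).
$$
Let $\cB\subset\ker\bA$ be the saturated lattice of coboundaries. It has rank $e$.

A cocycle that represents a Selmer class factors through $G$, and it vanishes on inertia outside $\Sigma$ and the $p_i$. It is a coboundary at $p_i$, because $\tau_{p_i}-1$ is invertible on $V_D$. Hence
\begin{equation}\label{eq:kernel}
\rk\ker\bA\geq e+\dim\HH^1_f(\Q,V_D).
\end{equation}

We call $f$ a \emph{solution modulo $2^N$} if $\bA f\equiv0\pmod{2^N}$. For such an $f$, and for $v\in\Sigma$ or $v\mid D$, we can write
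\begin{equation}\label{eq:decomp}
f_v=\xi_v+\delta_v,\qquad\delta_v\equiv0\pmod{2^N}.
\end{equation}
For $v\in\Sigma$ we choose $\xi_v\in Z_v$. For $v=p_i$ we always take $\xi_v$ to be the coboundary of $u_i$, so that $\delta_v(\tau_v)=0$ and $\delta_v(\sigma_v)=A_if$. Lemma \ref{lem:rec}(c) gives $f(R)\subset2^NT$.

\subsection{Leading terms}
Let $\ord f$ be the largest $j$ such that all coordinates of $f$ lie in $V^j$. The image of $f$ in $(V^j/V^{j+1})^{\#\Sigma+n}$ is its \emph{leading term}. We record it as a pair $(a,s)\in\cQ\times\F_2^n$, where $a$ is the product of the $a_v$ whose coordinate is non-zero. The lattice $\cB$ contains elements of every order $j\geq0$, and they all have $s=\mathbf 1=(1,\dots,1)$. Put
$$
(\Lambda s)_i=\sum_{l\neq i}[p_l/p_i]\,(s_l+s_i).
$$
Let $b_j\in\cQ$ be the product of those $a_v$, $v\in\Sigma$, for which $x_v-1$ induces a non-zero map $V^{j-1}/V^j\to V^j/V^{j+1}$.

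\begin{lem}\label{lem:graded}
If $f$ has order $j$ and leading term $(a,s)$, then the image of $A_if$ in $V^j/V^{j+1}$ is
$$
(\Lambda s)_i+[a/p_i]+[b_j/p_i]\,s_i .
$$
Moreover, $b_j$ and $b_{j+1}$ have opposite signs.
\end{lem}

\begin{proof}
The formula is the contribution of the words of length one to \eqref{eq:row}. For the signs, note that $\bar\pi=-\zeta^{-1}\pi$. Hence
$$
(x_\infty-1)\pi u=\pi(x_\infty-1)u-(1+\zeta^{-1})\pi\,x_\infty u,
$$
and $\ord(1+\zeta^{-1})=1$ because $m\geq4$.
\end{proof}

\begin{lem}\label{lem:tight}
For every $\epsilon>0$ there is an integer $d$ such that $\dim\ker(\bA\bmod2)\leq d$ for all but $\epsilon X$ of the $D\leq X$, whatever choices are made in Section \ref{subsec:pres}.
\end{lem}

\begin{proof}
The dimension is at most the sum, over $0\leq j<e$, of the dimensions of the kernels of the maps in Lemma \ref{lem:graded}. The expression in that lemma is the additive Hilbert symbol $(a\prod_lp_l^{s_l},-b_jD)_{p_i}$. Impose in addition that $a=1$ and that the symbol vanishes at the places in $\Sigma$. This lowers the dimension by at most $2\#\Sigma$. What remains consists of positive divisors of $D$ that are norms from $\Q(\sqrt{-b_jD})$. The lemma now follows from \eqref{eq:FK}, applied to the fields $\Q(\sqrt{bD})$ with $b\in\cQ$.
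\end{proof}

\subsection{Normalizing a pair of solutions}\label{subsec:generic}
Call $s\in\F_2^n$ \emph{admissible} if it is not constant and, for some $a,b\in\cQ$,
$$
(\Lambda s)_i=[a/p_i]+[b/p_i]\,s_i\qquad\text{for all }i.
$$
Call a pair $(s,s')$ \emph{admissible} if $s$ is admissible, the vectors $\mathbf1,s,s'$ are linearly independent and, for some $a',b',c'\in\cQ$,
$$
(\Lambda s')_i=[a'/p_i]+[b'/p_i]\,s'_i+[c'/p_i]\,s_i\qquad\text{for all }i.
$$
Suppose given an integer $r_0$ and disjoint sets $I^-,I^+\subset\{1,\dots,n\}$. We say that $D$ is \emph{generic} if the following conditions hold.
\begin{itemize}
\item[(G0)] For each $a\neq1$ in $\cQ$ there is an $i$ with $[a/p_i]=1$.
\item[(G1)] For each admissible $s$ and each $(a,b)\neq(1,1)$ in $\cQ^2$ there is an $i$ with $[a/p_i]\neq[b/p_i]s_i$.
\item[(G2)] For each admissible pair, $(s_i,s'_i)$ takes each of its four possible values at least $r_0$ times on $I^-$ and at least $r_0$ times on $I^+$.
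\end{itemize}
For $\lambda\in\cO^+$ put $\nu(\lambda)=\min_g\ord(g\lambda-\lambda)$, which is infinite if $\lambda\in\Z_2$.

\begin{prop}\label{prop:normal}
Let $D$ be generic and let $k$ be large in terms of $m$. Let $f,f'$ be solutions modulo $2^{2k}$ that are linearly independent in $\cC/(\cB+2\cC)$. After adding elements of $\cB$ to $f$ and $f'$, and perhaps exchanging them, there is a $\lambda\in\cO^+$ with the following property. Put $y=f'-\lambda f$, $j_0=\ord f$ and $j=\ord y$, and let $(a,s)$ and $(a',s')$ be the leading terms of $f$ and $y$. Then
\begin{equation}\label{eq:depth}
j_0\leq j<e+\ord(e),\qquad j\leq j_0+\nu(\lambda)-1,
\end{equation}
and $(s,s')$ is an admissible pair.
\end{prop}

\begin{proof}
Choose $f$ and $f'$ of maximal order in their cosets modulo $\cB$, and label them so that $\ord f\leq\ord f'$. Both orders are less than $e$. If $s$ were constant, we could make it zero by adding a coboundary. By maximality we would then have $a\neq1$, and Lemma \ref{lem:graded} would contradict (G0). So $s$ is admissible.

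Now let $\lambda\in\cO^+$ and the representative $f'$ of its coset be arbitrary, and write $\nu=\nu(\lambda)$. For $g\in F$,
\begin{equation}\label{eq:comm}
(\lambda f)(g)-\lambda\cdot f(g)\in V^{j_0+\nu}.
\end{equation}
Therefore
\begin{equation}\label{eq:Ay}
A_iy\equiv(\sigma_{p_i}\lambda-\lambda)\,\sigma_{p_i}u_i\pmod{V^{j_0+\nu}+2^{2k}T}.
\end{equation}
Suppose that $\nu$ is finite. Then $g\mapsto g\lambda-\lambda$ is a non-zero homomorphism from the cyclic group $\Gal(K^+/\Q_2)$ to $\pi^\nu\cO/\pi^{\nu+1}\cO$, so it is the character of $\sqrt2$. The right side of \eqref{eq:Ay} thus lies in $V^{j_0+\nu-1}$, with image $[2/p_i]s_i$ modulo $V^{j_0+\nu}$. By (G1) this is non-zero for some $i$. Since $A_iy\in V^j$, we conclude that
$$
j_0+\nu-1\geq\min(j,2ke).
$$
This also holds if $\nu$ is infinite.

Let $\lambda_0\in\Q_2$ be the average of the conjugates of $\lambda$, so that $\ord(\lambda-\lambda_0)\geq\nu-\ord(e)$. Then $\ord(f'-\lambda_0f)\geq\min(j,2ke)-\ord(e)$. By independence, $f'-\lambda_0f\notin2\cC$. Since $k$ is large, the two upper bounds in \eqref{eq:depth} follow for every choice of $\lambda$ and $f'$.

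Choose $\lambda$ and $f'$ so that $j$ is maximal. Then $j\geq j_0$. By \eqref{eq:Ay} and Lemma \ref{lem:graded},
\begin{equation}\label{eq:sprime}
(\Lambda s')_i=[a'/p_i]+[b_j/p_i]\,s'_i+[c'/p_i]\,s_i\quad\text{for all $i$, with }c'\in\{1,2\}.
\end{equation}
It remains to show that $s'$ is not in the span of $\mathbf1$ and $s$. After adding a coboundary to $f'$, we need only exclude $s'=0$ and $s'=s$.

If $s'=0$, then $a'\neq1$, and \eqref{eq:sprime} contradicts (G1). If $s'=s$ and $j-j_0$ is even, add to $\lambda$ an element of $\cO^+$ of order $j-j_0$. This gives a maximal choice with $s'=0$, which we have just excluded. If $s'=s$ and $j-j_0$ is odd, compare \eqref{eq:sprime} with the equation for $s$. We get $[aa'/p_i]=[b_jb_{j_0}c'/p_i]s_i$ for all $i$. The class $b_jb_{j_0}c'$ is negative by Lemma \ref{lem:graded}, so this again contradicts (G1).
\end{proof}

\section{A Reciprocity Identity}\label{sec:rec}

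\subsection{Cup products}
For $f,f'\in\cC$ there is a unique continuous function $z=z_{f,f'}\colon F\to K(1)$ that vanishes on the letters and satisfies
$$
z(gg')=z(g)+gz(g')+h\big(f(g),gf'(g')\big).
$$
Indeed, these conditions say that
\begin{equation}\label{eq:heis}
g(w,u,t)=\big(gw+h(f(g),gu)+tz(g),\ gu+tf'(g),\ t\big)
\end{equation}
defines an action of $F$ on $K(1)\oplus V\oplus\Q_2$. Comparing coboundaries gives
\begin{equation}\label{eq:sym}
z_{f,f'}(g)-\ov{z_{f',f}(g)}=h\big(f(g),f'(g)\big)-\eta(g),
\end{equation}
where $\eta\colon F\to K(1)$ is the crossed homomorphism with $\eta(x_v)=h(f(x_v),f'(x_v))$.

The same construction applies to $F_v$ with its basis $g_{v,i}$. For $\xi,\xi'\in Z^1(F_v,T)$ put $C_v(\xi,\xi')=z_{\xi,\xi'}(r_v)$. This is a limit of $\Z_2$-linear combinations of the terms $h(g\xi(g_{v,i}),g'\xi'(g_{v,i'}))$ with $g,g'\in F_v$. We have
\begin{equation}\label{eq:local}
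z_{f,f'}(r_v)=C_v(f_v,f'_v)+\sum_i\partial_{v,i}\,z_{f,f'}(g_{v,i}).
\end{equation}
If $\xi$ and $\xi'$ are cocycles of $G_v$ with cup product zero in $\HH^2(G_v,\Q_2(1))$, then $\tr C_v(\xi,\xi')=0$. For in that case $\tr z_{\xi,\xi'}$ differs from a cochain of $G_v$ by a crossed homomorphism, and the latter vanishes at $r_v$ by Lemma \ref{lem:rec}(a).

Modulo the span of $h(f(R),f'(R))$, the function $z$ is a homomorphism on $R$. For $\omega\in R$,
$$
z(g\omega g^{-1})=gz(\omega)+h\big(f(g),gf'(\omega)\big)-h\big(gf(\omega),f'(g)\big).
$$
Lemma \ref{lem:rec}(b) therefore gives, modulo that span,
\begin{equation}\label{eq:star}
\sum_v\Big(\eps_vz(r_v)+(x_v-\kappa(x_v))z(\omega_v)+h\big(f(x_v),x_vf'(\omega_v)\big)-h\big(x_vf(\omega_v),f'(x_v)\big)\Big)\equiv0 .
\end{equation}
Here and in the rest of this section $v$ runs over $\Sigma$ and the $p_i$. The other letters act trivially in \eqref{eq:heis}, so their terms vanish.

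\subsection{The invariant $\beta$}
Let $f,f'$ be solutions modulo $2^{2k}$, with decompositions $f_v=\xi_v+\delta_v$ and $f'_v=\xi'_v+\delta'_v$ as in \eqref{eq:decomp}. Define
$$
\beta=\sum_v\Big(\eps_v\tr C_v(\xi'_v,\delta_v)+\big\langle f'(x_v),x_vf(\omega_v)\big\rangle\Big)\in\Z_2 .
$$

\begin{prop}\label{prop:vanish}
If $f'$ is congruent modulo $2^k$ to a solution modulo $2^{3k}$, then $\beta\equiv0\pmod{2^{3k}}$.
\end{prop}

\begin{proof}
Let $f''$ be that solution, with local cocycles $\xi''_v\equiv f''_v\pmod{2^{3k}}$. Apply $\tr$ to \eqref{eq:star} for the pair $(f'',f)$, and use \eqref{eq:local}. On $K(1)$ we have $\tr\circ\,\partial=0$ whenever $\kappa(\partial)=0$. Also $f''(R)\subset2^{3k}T$. Hence
$$
\sum_v\Big(\eps_v\tr C_v(\xi''_v,f_v)+\big\langle f''(x_v),x_vf(\omega_v)\big\rangle\Big)\equiv0\pmod{2^{3k}}.
$$
By isotropy $\tr C_v(\xi''_v,\xi_v)=0$, so $f_v$ can be replaced by $\delta_v$. Since $\delta_v$ and $f(\omega_v)$ are divisible by $2^{2k}$, we can then replace $\xi''_v$ by $\xi'_v$ and $f''$ by $f'$.
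\end{proof}

\subsection{Replacing $f'$ by $f'-\lambda f$}
Let $\Gamma$ be the list of the elements $g_{v,i}$ and $\omega_v$ with $v\in\Sigma$. By the \emph{fixed data} we mean the choices of Section \ref{subsec:pres}, the coordinates of $f$ and $f'$, the number $\lambda$ and, for $v\in\Sigma$, the cocycles $\xi_v,\xi'_v$ and the actions of $x_v$ and $F_v$ on $V_D$.

\begin{prop}\label{prop:skew}
Let $k$ be large in terms of $m$, let $\lambda\in\cO^+$, and suppose that $y=f'-\lambda f$ satisfies \eqref{eq:depth}. Then, modulo $2^{3k}$,
\begin{equation}\label{eq:beta}
\beta\equiv\sum_{i=1}^n\big\langle y(x_{p_i}),\ \gamma_{p_i}A_if+\zeta f(\omega_{p_i})\big\rangle+\sum_{g\in\Gamma}\big\langle w_g,f(g)\big\rangle+\sum_{g\in\Gamma}\tr\big(c_g\,z_{f,f}(g)\big)+\Theta .
\end{equation}
Here $\gamma_p\in\cO^\times$ depends only on $p$. The elements $w_g\in V^j$ and $c_g\in\pi^{j-j_0}\cO$ depend only on the fixed data. The number $\Theta\in\Q_2$ is a sum of terms, each of which depends only on the fixed data and at most one pair $(p_i,\chi_D(\sigma_{p_i}))$.
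\end{prop}

\begin{proof}
Put $\theta=\pi^{-1}$, so that $\theta+\bar\theta=1$. We apply the functional $\phi(w)=\tr(\theta\lambda w)$ to \eqref{eq:star} for the pair $(f,f)$, and subtract the result from $\beta$. Write $z=z_{f,f}$. Terms that are quadratic in $f(R)$ or in the $\delta_v$ lie in $2^{4k-2}\Z_2$ and are ignored.

\smallskip\noindent\textbf{Step 1: the terms involving $z(g)$.}
Since $h(u,w)-h(w,u)=h(u,w)+\ov{h(u,w)}$, the last two terms of \eqref{eq:star} contribute $\langle\lambda f(x_v),x_vf(\omega_v)\rangle$. By \eqref{eq:local}, the other terms contribute $\eps_v\phi(C_v(f_v,f_v))$ and the values $\phi(\partial z(g))$, where $(\partial,g)$ is one of the pairs
\begin{equation}\label{eq:pairs}
(\eps_v\partial_{v,i},\ g_{v,i}),\qquad(x_v-\kappa(x_v),\ \omega_v).
\end{equation}
For each pair $\kappa(\partial)=0$. Hence $\phi(\partial w)=\tr(\alpha w)$ for an $\alpha$ in the $\Z_2$-span of the differences $g'(\theta\lambda)-\theta\lambda$. Put
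$$
\alpha^+=\alpha+\bar\alpha,\qquad\iota=\alpha-\theta\alpha^+ .
$$
Then $\bar\iota=-\iota$. Also $\alpha^+$ lies in the span of the $g'\lambda-\lambda$, so \eqref{eq:depth} gives
\begin{equation}\label{eq:alpha}
\ord(\theta\alpha^+)\geq\nu(\lambda)-1\geq j-j_0 .
\end{equation}
We have $\tr(\iota w)=\frac12\tr(\iota(w-\bar w))$. By \eqref{eq:sym}, therefore,
\begin{equation}\label{eq:three}
\phi(\partial z(g))=\tr\big(\theta\alpha^+z(g)\big)+\tfrac12\tr\big(\iota\,h(f(g),f(g))\big)-\tfrac12\tr\big(\iota\,\eta(g)\big).
\end{equation}
The middle term can be ignored when $g=\omega_v$.

\smallskip\noindent\textbf{Step 2: the local quadratic forms.}
Fix $v$. Index $\alpha$ and $\iota$ for the first pair in \eqref{eq:pairs} by $i$, and write $\xi_i=\xi(g_{v,i})$. The remaining middle terms combine with $C_v$ to give $q_v(f_v)$, where
$$
q_v(\xi)=\eps_v\phi(C_v(\xi,\xi))+\tfrac12\sum_i\tr\big(\iota_i\,h(\xi_i,\xi_i)\big).
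$$
Take $\xi=\xi_v$ and $\delta=\delta_v$. Since $\xi(r_v)=0$, formula \eqref{eq:sym} on $F_v$ gives
$$
\ov{C_v(\delta,\xi)}=C_v(\xi,\delta)+\sum_i\partial_{v,i}\,h(\xi_i,\delta_i).
$$
It follows that
$$
\eps_v\phi(C_v(\delta,\xi))=\eps_v\tr\big(\bar\theta\lambda\,C_v(\xi,\delta)\big)+\sum_i\tr\big(\bar\alpha_i\,h(\xi_i,\delta_i)\big).
$$
Using $\theta+\bar\theta=1$ and $\bar\alpha_i+\iota_i=\bar\theta\alpha_i^+$, we obtain
\begin{equation}\label{eq:polar}
q_v(f_v)\equiv q_v(\xi)+\eps_v\tr\big(\lambda\,C_v(\xi,\delta)\big)+\sum_i\big\langle\bar\theta\alpha_i^+\xi_i,\delta_i\big\rangle .
\end{equation}
After the subtraction, the place $v$ thus contributes
\begin{equation}\label{eq:vterm}
\eps_v\tr\big(C_v(\xi'_v,\delta)-\lambda C_v(\xi,\delta)\big)+\big\langle y(x_v),x_vf(\omega_v)\big\rangle-\sum_i\big\langle\bar\theta\alpha_i^+\xi_i,\delta_i\big\rangle-q_v(\xi)
\end{equation}
to $\beta$, together with the negatives of the first and last terms of \eqref{eq:three} for its pairs.

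\smallskip\noindent\textbf{Step 3: the primes $v=p$ dividing $D$.}
The element $\tau_p$ acts trivially on $K(1)$. So $\alpha=0$ for the pairs with $g=\sigma_p$ and $g=\omega_p$. Also $z(\tau_p)=0$ and $\delta(\tau_p)=0$. Hence the first term of \eqref{eq:three} and the sum over $i$ in \eqref{eq:vterm} both vanish.

If $\xi$ is the coboundary of $u$, then $z_{\xi,\delta}(g)+h(u,\delta(g))$ is a crossed homomorphism $F_p\to K(1)$. It vanishes at $\tau_p$, and hence at $r_p$. Therefore
$$
C_p(\xi,\delta)=-h\big(u,(1-\zeta^p)\delta(\sigma_p)\big).
$$
For $p=p_i$ the first two terms of \eqref{eq:vterm} now give the $i$-th term of the first sum in \eqref{eq:beta}, with $\gamma_p=\eps_p(\zeta^p-1)/(\zeta^{-1}-1)$.

\smallskip\noindent\textbf{Step 4: the places $v\in\Sigma$.}
By \eqref{eq:depth} and \eqref{eq:comm}, $g\xi'_v(g_{v,i})-\lambda\,g\xi_v(g_{v,i})\in V^j$ for all $g\in F_v$. Together with \eqref{eq:alpha}, this shows that the first and third terms of \eqref{eq:vterm} are pairings of elements of $V^j$ with the values $\delta_i=f(g_{v,i})-\xi_i$. The second term is a pairing of an element of $V^j$ with $f(\omega_v)$. Up to a constant, these give the second sum in \eqref{eq:beta}. The first terms of \eqref{eq:three} give the third sum, with $c_g=-\theta\alpha^+$.

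What is left consists of that constant, the $q_v(\xi_v)$, and the terms containing $\eta(g)$. We have $\eta(g)=\sum_x(\partial g/\partial x)\,h(f(x),f(x))$, the sum being over letters, and the action on $K(1)$ does not depend on $D$. So all of these have the form required of $\Theta$.
\end{proof}

\section{Boxes of Twists}\label{sec:boxes}

In this section $r_0$ is fixed, $X\to\infty$ and $L=\log X$.

\subsection{Boxes}
Put $Y=\exp(L^{1/100})$. Cut $(Y,\infty)$ into consecutive intervals $(Q,Q(1+1/L)]$. For $Q\leq X$ each contains $\gg Q/L^2$ primes. A \emph{box} is a set of integers $D=p_1\cdots p_n$ in which the prime factors up to $Y$ are fixed, and each other factor $p_i$ ranges over the set $X_i$ of all primes in one interval. The intervals are required to be distinct. A box carries the uniform probability measure.

Let $W$ be the set of indices of the varying factors. Let $I^-$ be the set of $i\in W$ whose interval lies below $\exp(L^{1/3})$, and $I^+$ the set of those whose interval lies above $\exp(L^{2/3})$.

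Fix a constant $B$, large in terms of $\#\Sigma$. A box is \emph{good} if it lies in $[1,X]$, if
\begin{equation}\label{eq:typical}
n\leq2\log L,\qquad n-\#W\leq0.02\log L,\qquad\#I^\pm\geq0.3\log L,
\end{equation}
and if
\begin{equation}\label{eq:good}
\Big|\sum_{p\in X_i}\Big(\frac ap\Big)\Big|\leq L^{-B}\,\#X_i
\end{equation}
for every $i\in W$ and every square class $a\neq1$ generated by $\cQ$ and the fixed factors.

\begin{lem}\label{lem:boxes}
All but $o(X)$ of the $D\leq X$ lie in good boxes.
\end{lem}

\begin{proof}
The Tur\'an--Kubilius inequality gives \eqref{eq:typical} for almost all $D$. The number of $D$ with two prime factors in one interval is $O(X(\log L)/L)$. So is the number of remaining $D$ whose box does not lie in $[1,X]$.

For \eqref{eq:good} write $a=a'a''$, with $a'\in\cQ$ and $a''$ a positive divisor of $D$. Fix an interval. Call a positive squarefree $a''$ prime to $\Sigma$ bad if \eqref{eq:good} fails for some $a'$ with $a'a''\neq1$. By Siegel--Walfisz, no $a''\leq L^{32(B+5)}$ is bad. By \eqref{eq:bilinear}, the bad values have density $O(L^{-3})$ in each larger dyadic range. So the sum of $1/a''$ over the bad $a''\leq X$ is $O(L^{-2})$. Hence the number of $D$ that are divisible by $pa''$, with $a''$ bad for the interval of $p$, is $O(XL^{-2}\sum_{p\leq X}1/p)=o(X)$.
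\end{proof}

\subsection{Genericity}

\begin{lem}\label{lem:generic}
In a good box, $D$ is generic with probability $1-o(1)$, uniformly in the box.
\end{lem}

\begin{proof}
Consider the bits $[a_v/p_i]$ and $[p_l/p_i]$, for $i\in W$, $v\in\Sigma$ and $l<i$. Every non-trivial character of these bits has mean at most $L^{-B}$ in absolute value. This follows from \eqref{eq:bilinear} if the character involves a symbol $[p_l/p_i]$ with $l\in W$, and from \eqref{eq:good} otherwise. So each affine subspace has probability within $L^{-B}$ of its probability for independent uniform bits.

Once the $[a_v/p_i]$ are fixed, quadratic reciprocity makes the admissibility equations with $i\in W$ into affine conditions on the bits. Below we sum the probabilities of $L^{O(\#\Sigma)}$ such affine subspaces. We may therefore assume that the bits are independent and uniform.

We claim that the equations with $i\in W$ hold with probability at most $2^6\cdot4^{-\#W}$, for given $\mathbf1,s,s'$ linearly independent and given classes in $\cQ$. Put $\mathbf s_i=(s_i,s'_i)$. A dependence among the linear parts of the equations is a family $\mathbf w_i\in\F_2^2$, zero outside $W$, such that
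$$
(\mathbf w_i+\mathbf w_l)\cdot(\mathbf s_i+\mathbf s_l)=0\qquad\text{for $i\in W$ and all $l$.}
$$
Choose three indices $l$ at which the $\mathbf s_l$ are distinct. For each $i$ the three vectors $\mathbf s_i+\mathbf s_l$ span $\F_2^2$. So a dependence is determined by its values at these three indices, which proves the claim. In the same way, the equations for a single non-constant $s$ hold with probability at most $2^2\cdot2^{-\#W}$.

With probability $1-o(1)$, each $b\neq1$ in $\cQ$ has $[b/p_i]=1$ for at least $\#W/3$ indices $i\in W$. This gives (G0), and (G1) for $b=1$. For $b\neq1$, a vector $s$ violating (G1) is determined at those indices. The expected number of admissible such vectors is
$$
O\big(2^{n-\#W/3}\,2^{-\#W}\big)=o(1).
$$
The expected number of admissible pairs violating (G2) on $I^\pm$ is
$$
O\big(n^{r_0}(3/4)^{\#I^\pm}4^{n-\#W}\big),
$$
which is also $o(1)$ by \eqref{eq:typical}.
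\end{proof}

\subsection{Governing fields}
Fix a good box, and let $\cP$ be the set of all primes that occur in it. For distinct primes $\ell_1,\dots,\ell_r,q\in\cP$ put
\begin{equation}\label{eq:phi}
\varphi(\ell_1,\dots,\ell_r,q)=\sum\big(\mu_{\sigma_q}+\mu_{\omega_q}\big)\big(x_{\ell_{i_1}}\cdots x_{\ell_{i_{r-1}}}x_{\ell_r}\big)\bmod2 ,
\end{equation}
where $(i_1,\dots,i_{r-1})$ runs over the orderings of $\{1,\dots,r-1\}$.

\begin{prop}\label{prop:govern}
For large $X$ the places above the primes in $\cP$ can be chosen so that the following holds, for any choice of the lifts and of the $\omega_v$. Let $2\leq r\leq r_0$. Let $\ell_1,\dots,\ell_r$ range over $r$ different sets $X_i$ with $i\in I^-$, and let $q$ range over a set $X_i$ with $i\in I^+$. Then
$$
\big|\E\,(-1)^\varphi\,\Phi_0\cdots\Phi_r\big|\leq\exp(-L^{1/200})
$$
for all functions $\Phi_i$ of modulus at most one, each of which is independent of at least one variable.
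\end{prop}

\begin{proof}
Let $\mathcal R=\F_2[t_1,\dots,t_{r-1}]/(t_1^2,\dots,t_{r-1}^2)$. Let $U$ be the group of affine maps of $\mathcal R$ generated by translation by $1$ and the multiplications by the $1+t_i$. For $u\in U$ let $\Psi(u)$ be the coefficient of $t_1\cdots t_{r-1}$ in $u(0)$. Translation by $t_1\cdots t_{r-1}$ is central in $U$, lies in $[U,U]$, and changes $\Psi$ by $1$. Hence the average of $(-1)^\Psi$ under conjugation is a combination of irreducible characters of degree greater than one.

A cube $\prod_i\{\ell_i,\ell'_i\}$ with all $\ell_i\neq\ell'_i$ defines a surjection $F\to U$. It sends $x_{\ell_i}$ and $x_{\ell'_i}$ to multiplication by $1+t_i$ if $i<r$, and to translation by $1$ if $i=r$. It kills the other letters. Call the cube \emph{governing} if this map factors through $G$. By \eqref{eq:magnus}, the sum of $\varphi$ over the vertices of a governing cube is
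$$
\Psi(\sigma_q)+\Psi(\omega_q)=\Psi(\sigma_q).
$$

Sort the tuples $(\ell_1,\dots,\ell_r)$ into $O_r(1)$ classes according to the parities of all the numbers $\mu_{\sigma_{\ell_i}}(x_{\ell_{i_1}}\cdots x_{\ell_{i_l}})$ with $l\geq1$ and $i,i_1,\dots,i_l$ distinct. We claim that a cube whose vertices lie in one class is governing. By Lemma \ref{lem:rec}(c) we need only check that $\sigma_\ell$ commutes with $x_\ell$ in $U$ for $\ell\in\{\ell_i,\ell'_i\}$. For $i<r$ this says that $t_i\,\sigma_\ell(0)=0$. For $i=r$ it says that $\sigma_\ell$ is a translation. In both cases the coefficients that must vanish are sums of the above parities over all $2^l$ choices of primes in the coordinates $i_1,\dots,i_l$. These sums are even, which proves the claim.

Apply \eqref{eq:box} to the product of $(-1)^\varphi$ with the indicator function of a class. The right side of \eqref{eq:box} is at most
\begin{equation}\label{eq:gov}
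O(L^2/Y)+\E_{\rm cubes}\Big(\mathbf 1_{\rm governing}\cdot\big(\E_q(-1)^{\Psi(\sigma_q)}\big)^2\Big),
\end{equation}
where the first term accounts for the degenerate cubes.

Choose the places above the primes in $\bigcup_{i\in I^+}X_i$ independently and uniformly at random, and fix the others. The maps to $U$ kill inertia at those primes. So the set of governing cubes, and their fields $M$, do not depend on the random choices. The images of the $\sigma_q$ in $U$ are independent and uniform in their conjugacy classes.

Each $M$ is unramified outside $2$, $\infty$ and the primes of its cube, so $\log|d_M|\ll L^{1/3}$. On the other hand $\log q\geq L^{2/3}$. By Lemma \ref{lem:cheb} and independence, the expected value of $(\E_q(-1)^{\Psi(\sigma_q)})^2$ is $O(\exp(-L^{1/4}))$. Thus \eqref{eq:gov} has expected value $O(L^2/Y)$. There are $O(n^{r_0+1})$ ways to choose $r$ and the ranges of the variables. So some choice of places makes \eqref{eq:gov} at most $\exp(-L^{1/101})$ for all of them at once. Taking $2^{r+1}$-th roots and summing over the classes proves the proposition.
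\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Gaps among the elementary divisors}
Choose a basis of $\cC$ that puts $\bA$ in Smith normal form. Each basis vector then has an exponent in $\{0,1,2,\dots,\infty\}$, namely the $2$-adic valuation of its image. We say that $D$ has a \emph{gap at $k$} if no exponent lies strictly between $k$ and $3k$.

\begin{prop}\label{prop:gap}
Let $k$ be an even integer, large in terms of $V$, and let $r_0\geq4ke$. Take a good box, with places chosen as in Proposition \ref{prop:govern}. The probability that $D$ is generic, has a gap at $k$, and satisfies $\dim\HH^1_f(\Q,V_D)\geq2$ is at most $2^{-k/2}+o(1)$, uniformly in the box.
\end{prop}

\begin{proof}
Call such a $D$ exceptional.

\smallskip\noindent\textbf{Step 1: atoms.}
The module $\cC$ is the same for all $D$ in the box. Partition the box into \emph{atoms} according to
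\begin{itemize}
\item[(i)] the values of $\chi_D$ at the $x_v$ and $g_{v,i}$ for $v\in\Sigma$, and at $\sigma_{p_1},\dots,\sigma_{p_n}$;
\item[(ii)] the maps $A_1,\dots,A_n$ and the maps $f\mapsto f(g_{v,i})$ for $v\in\Sigma$, taken modulo $2^{2k}$.
\end{itemize}
There are $\exp(O_k(n^2))$ atoms. On each of them the lattices $Z_v$ and $\cB$ and the map $\bA\bmod2^{2k}$ are constant.

Fix an atom. Compute (ii) on the whole box by \eqref{eq:magnus} and \eqref{eq:row}, with the $x_v$ for $v\in\Sigma$ acting as they do on this atom. Only words of length at most $2ke$ matter. Also $\chi_D=\prod_i\chi_{p_i}$. So the atom is a fiber of a map to a finite abelian group, and this map is a sum of maps that each depend on at most $2ke+1$ of the $p_i$. By orthogonality, the indicator function of the atom is an average of products of functions of modulus one, each depending on at most $2ke+1$ of the $p_i$.

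\smallskip\noindent\textbf{Step 2: a congruence for exceptional $D$.}
For exceptional $D$, let $\cN_D$ be the span of the basis vectors with exponent at least $3k$. It contains $\cB$, and it has rank at least $e+2$ by \eqref{eq:kernel}. Because of the gap, $\cN_D+2^k\cC$ is the sum of $2^k\cC$ and the group of solutions modulo $2^{2k}$. It therefore depends only on the atom.

Suppose that the atom contains an exceptional $D_1$. Choose $f,f'\in\cN_{D_1}$ that are independent in $\cC/(\cB+2\cC)$, and normalize them by Proposition \ref{prop:normal}. This gives $\lambda$, $y$, $j_0$, $j$, $s$ and $s'$. The vectors $f$ and $f'$ are solutions modulo $2^{2k}$ for every $D$ in the atom, and the same $\xi_v,\xi'_v$ $(v\in\Sigma)$ serve for all of them. So $\beta=\beta(D)$ is defined on the atom, and \eqref{eq:beta} holds there with constant fixed data. By Proposition \ref{prop:vanish},
\begin{equation}\label{eq:zero}
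\beta(D)\equiv0\pmod{2^{3k}}\qquad\text{for every exceptional $D$ in the atom.}
\end{equation}

\smallskip\noindent\textbf{Step 3: character sums.}
Let $\psi$ be a character of $\Q_2$ with kernel $2^N\Z_2$, where $5k/2<N\leq3k$. We claim that
\begin{equation}\label{eq:charsum}
\big|\E\big(\mathbf1_{\rm atom}\,\psi(\beta)\big)\big|\leq\exp(-L^{1/200}).
\end{equation}
Let $r$ be the least integer such that $\psi$ is trivial on $\langle V^j,V^{j_0+r}\rangle$. On $V^j\times V^{j_0+r-1}$, the function $\psi(\langle\,,\rangle)$ is then $-1$ raised to the product of the images in the two graded pieces. By \eqref{eq:depth} we have $r=eN+O_V(1)$, so $2ke<r\leq r_0$.

Using (G2) for $D_1$, choose
\begin{itemize}
\item $r-1$ indices in $I^-$ with $(s_i,s'_i)=(0,0)$;
\item one index in $I^-$ with $(s_i,s'_i)=(1,0)$;
\item one index in $I^+$ with $(s_i,s'_i)=(0,1)$.
\end{itemize}
Call the primes at these indices $\ell_1,\dots,\ell_{r-1}$, then $\ell_r$, and then $q$. Fix all the other factors of $D$. Expand \eqref{eq:beta} in words. We determine the terms that involve all $r+1$ varying primes and are not killed by $\psi$. There are none in $\Theta$.

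In the second sum of \eqref{eq:beta}, a word of length $l$ contributes an element of $\langle V^j,V^{j_0+l-1}\rangle$. Only $l\leq r$ matters, and such a word omits a varying prime.

In the third sum we expand the action \eqref{eq:heis}. A word of length $l$ contributes an element of $\langle V^j,V^{j_0+l-2}\rangle$. So we need only consider the words $y_1\cdots y_{r+1}$ in which each varying prime occurs exactly once. Their letters act trivially on $K(1)$, so such a word contributes a multiple of
$$
\big\langle c_gf(y_1),\ \zeta(\zeta-1)^{r-1}f(y_{r+1})\big\rangle .
$$
Only one varying prime has $s_i=1$. Hence $f(y_1)$ or $f(y_{r+1})$ lies in $V^{j_0+1}$, and $\psi$ kills the term.

In the first sum only words of length at most $r$ matter. To involve all the varying primes, the index $i$ must belong to one of them and the word must be an ordering of the other $r$. Such a term survives only if $s'_i=1$, that is, only if $p_i=q$. At that index $s_i=0$. By \eqref{eq:magnus} and \eqref{eq:row}, the word must then end in $x_{\ell_r}$. The total contribution of these terms to $\psi(\beta)$ is $(-1)^\varphi$, with $\varphi$ as in \eqref{eq:phi}.

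On the atom, $\psi(\beta)$ is therefore $(-1)^\varphi$ times a product of functions of modulus one, each of which omits a varying prime. By Step 1 the indicator function of the atom is an average of such products, since $r+1>2ke+1$. Proposition \ref{prop:govern} now gives \eqref{eq:charsum}.

\smallskip\noindent\textbf{Step 4: conclusion.}
Detect the congruence \eqref{eq:zero} by averaging over the characters of $\Z/2^{3k}\Z$. Those of order at most $2^{5k/2}$ contribute at most $2^{-k/2}$ times the probability of the atom. The others contribute at most $\exp(-L^{1/200})$. Summing over the $\exp(O_k((\log L)^2))$ atoms proves the proposition.
\end{proof}

\subsection{The final argument}

\subsubsection{Proof of Theorem \ref{thm:rep}}
Let $\epsilon>0$ and let $d$ be given by Lemma \ref{lem:tight}. Choose a large even integer $k_0$ with $(d+1)2^{-k_0/2}\leq\epsilon$, and put $r_0=4e\cdot3^dk_0$.

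If $\dim\ker(\bA\bmod2)\leq d$, then at most $d$ exponents are positive. So $D$ has a gap at one of the $d+1$ values $k=3^ik_0$ with $0\leq i\leq d$. The good boxes are disjoint subsets of $[1,X]$. By Lemmas \ref{lem:tight}, \ref{lem:boxes} and \ref{lem:generic} and Proposition \ref{prop:gap}, the number of $D\leq X$ with $\dim\HH^1_f(\Q,V_D)\geq2$ is at most $(2\epsilon+o(1))X$. Since $\epsilon$ is arbitrary, the reduction made in Section \ref{subsec:reps} completes the proof. \qed

\subsubsection{Proof of Theorem \ref{thm:main}}
Take $V=V_2A$, which satisfies \eqref{geom} and \eqref{line}. Summing a polarization defined over $\Q$ over $\mu_m$ gives a $\mu_m$-invariant polarization over $\Q$. Its Weil pairing satisfies \eqref{sympl}. We have $V_2A_D\cong V_D$, and $\dim\HH^1_f(\Q,V_2A_D)$ is the corank of $\Sel_{2^\infty}(A_D/\Q)$ by \cite[Ex.~3.11]{BK}. \qed

\subsubsection{Proof of Corollary \ref{cor:hyp}}
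Let $m=4g$, and let $\xi\in\mu_m$ act on $y^2=x^{2g+1}+x$ by $(x,y)\mapsto(\xi^2x,\xi^{2g+1}y)$. Then $-1$ is the hyperelliptic involution, so $\Z[\mu_m]$ acts on the Jacobian $A$. If $t^m=D$, the map $(x,y)\mapsto(t^2x,t^{2g+1}y)$ is an isomorphism onto $y^2=x^{2g+1}+Dx$. So the Jacobian of that curve is $A_D$. \qed

\subsubsection{Proof of Corollary \ref{cor:pure}}
For almost all $D$ the polynomial $x^{2^N}-D$ is irreducible. The permutation representation on its roots is the sum of the trivial character, the character of $\sqrt D$, and one summand for each $m=4,8,\dots,2^N$. That summand is $K$, with $g$ acting as $\chi_D(g)g$.

The space $V_2E$ is a line over $\Q_2(i)$ with a form $h_E$ as in Section \ref{subsec:reps}. The involution $i\otimes i$ commutes with $G_\Q$, and it splits $V_2E\otimes_{\Q_2}K$ into two lines over $K$. These correspond to the two embeddings of $\Q_2(i)$ in $K$. Each satisfies the hypotheses of Theorem \ref{thm:rep}, with $h(u\otimes a,w\otimes b)=h_E(u,w)a\bar b$. So for almost all $D$, each $m$ contributes at most $2$ to the rank. The character of $\sqrt D$ contributes at most $1$ for almost all $D$, by \cite[Thm.~1.1]{Sm25}. \qed

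\subsubsection{Some remarks on the hypotheses}\hfill
\begin{itemize}
\item[(i)] The hypothesis \eqref{geom} allows arbitrary Hodge--Tate weights. The only property of the local conditions at $\Sigma$ that we use is that they are isotropic and depend only on the local representation.
\item[(ii)] The hypothesis \eqref{line} and the choice of the prime $2$ make the graded pieces of $V$ trivial of order $2$. This is what reduces Lemmas \ref{lem:tight} and \ref{lem:generic} to statements about Legendre symbols.
\item[(iii)] The method needs $\zeta-1$ to be topologically nilpotent. It gives nothing for twists whose degree is not a prime power, such as the curves $y^2=x^3+D$ ordered by $|D|$.
\end{itemize}

\end{document}
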